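\documentclass[oribibl]{llncs}

\title{On the Polylogarithmic Hardness of\\ Feedback Arc Set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\usepackage{amssymb, amsmath}
\usepackage{xspace}
\usepackage{url}
\usepackage[margin=1.4in]{geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\lev}{lev}

\newcommand{\mas}{{\sc MAS}\xspace}
\newcommand{\fas}{{\sc FAS}\xspace}
\newcommand{\fvs}{{\sc DFVS}\xspace}
\newcommand{\ded}{{\sc DED$(k)$}\xspace}
\newcommand{\dvd}{{\sc DVD$(k)$}\xspace}
\newcommand{\lc}{{\sc Label-Cover}\xspace}
\newcommand{\vc}{{\sc Vertex-Cover}\xspace}
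\newcommand{\collapse}{\mathrm{NP}\subseteq\mathrm{QP}}

\begin{document}

\maketitle

\begin{abstract}
The \emph{minimum feedback arc set} problem (\fas) asks for an ordering
of the vertices of an $n$-vertex digraph with as few backward edges as
possible. An $O(\log n\log\log n)$-approximation has been known since
the 1990s, whereas the hardness results, including those which follow
from the recent proof of the Unique Games Conjecture, exclude only
constant factors. We prove that for every $\eps>0$, \fas has no
polynomial time $(\log n)^{1/6-\eps}$-approximation unless NP has
quasi-polynomial time algorithms. Under this assumption the
approximability of \fas is therefore $(\log n)^{\Theta(1)}$. The same
holds for directed feedback vertex set.

\smallskip
The reduction is deterministic and starts from ordinary \lc. In place of
the long code it uses a Gaussian space whose dimension is
polylogarithmic in the number of labels.

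\smallskip
Under the same assumption, the construction shows that \emph{DAG edge
deletion}, \ded, is hard to approximate within $\lfloor k/2\rfloor-\eps$
for all $4\le k\le(\log n)^{1/32}$, that the $k$-approximation for its
vertex version is optimal in this range, and that \vc is hard to
approximate within $2-(\log n)^{-1/10+\eps}$.
\end{abstract}

\section{Introduction}
\label{sec:intro}
A basic task on a directed graph is to arrange its vertices in a line so
that the edges point forward. If the edges are precedences between jobs,
the backward edges are the precedences which the schedule breaks.
Maximizing the number of forward edges is the \emph{maximum acyclic
subgraph} problem (\mas). Minimizing the number of backward edges is the
\emph{minimum feedback arc set} problem (\fas). For the purposes of
approximation \fas is equivalent to \emph{directed feedback vertex set}
(\fvs), in which vertices are deleted to destroy all directed cycles.
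Both appear on Karp's list of NP-complete problems~\cite{Karp}.

Kenkre, Pandit, Purohit and Saket~\cite{KPPS} studied these questions
for schedules with only $k$ time steps. Their minimization problem is
\emph{DAG edge deletion}, or \ded: remove a lightest set of edges from a
directed acyclic graph (DAG) so that no path with $k$ edges survives.
Here $k$ is part of the input and may grow with the graph.

The best constant factor for \mas is known to be $2$. Much less is known
about minimization, where the natural approximation factors are
unbounded and the known reductions are tailored to constant gaps. For
\fas they leave room, for example, for an $O(\log\log n)$-approximation.
This work shows that a power of $\log n$ is necessary. Throughout, QP
denotes $\mathrm{DTIME}(2^{(\log N)^{O(1)}})$.

\subsection{Related Work}
The best known approximation factor for \fas and \fvs is
$O(\log n\log\log n)$. It comes from Seymour's bound on the integrality
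gap of the cycle covering LP~\cite{Seymour}, which was made algorithmic
by Even, Naor, Schieber and Sudan~\cite{ENSS}.

For a long time the best NP-hardness factors were those inherited from
\vc, namely $1.36$~\cite{DS} and later $\sqrt2-\eps$~\cite{KMS}.
Assuming Khot's Unique Games Conjecture (UGC)~\cite{Khot}, Guruswami,
Manokaran and Raghavendra~\cite{GMR} ruled out a factor $2-\eps$ for
\mas and every constant factor for \fas. Svensson~\cite{Svensson}, and
then Guruswami and Lee~\cite{GL}, gave other proofs of the latter with
stronger structural guarantees. Preprints released by OpenAI in 2026
prove the UGC~\cite{OAI-UG}, and give direct proofs that it is NP-hard
to approximate \fvs and \fas within any constant~\cite{OAI-FVS} and \vc
within $2-\eps$~\cite{OAI-VC}. The reduction of~\cite{OAI-FVS} uses
Ramsey's theorem and Friedgut's junta theorem, and that paper notes that
it does not identify the growth rate of the approximation factor. We
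know of no earlier hardness factor $(\log n)^{\Omega(1)}$ for \fas.

For \ded, Kenkre et al.~\cite{KPPS} gave a $k$-approximation, and the
best factor now is $0.549(k+1)$, due to Kalantarzadeh, Klein and
Reis~\cite{KKR}. The vertex deletion version \dvd also has a
$k$-approximation. For \emph{constant} $k$, reductions from Unique Games
give hardness factors of $k-\eps$ for \dvd~\cite{Svensson} and
$\lfloor k/2\rfloor-\eps$ for \ded~\cite{KPPS}. As pointed out
in~\cite{KKR}, they do not settle the case in which $k$ depends on $n$.

\subsection{Our Results}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\eps>0$ be a constant. Unless $\collapse$, neither \fas nor \fvs
has a polynomial time $(\log n)^{1/6-\eps}$-approximation on unweighted
$n$-vertex digraphs.
\end{theorem}

Together with~\cite{Seymour,ENSS}, this places the optimal exponent of
$\log n$ between $1/6$ and $1$. We do not determine its exact value.
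Theorem~\ref{thm:main} is proved in Section~\ref{sec:fas} through a
structural statement, Theorem~\ref{thm:structure}. In
Section~\ref{sec:ded} we use the same statement to carry the lower
bounds of~\cite{Svensson,KPPS} from constant to polylogarithmic $k$.

\begin{theorem}\label{thm:ded}
Let $\eps\in(0,1)$ be a constant, and let $k=k(n)$ be an integer,
computable in time polynomial in $n$, with $4\le k\le(\log n)^{1/32}$
for large $n$. Unless $\collapse$, on $n$-vertex DAGs there is no
polynomial time $(\lfloor k/2\rfloor-\eps)$-approximation for \ded, and
no polynomial time $(k-\eps)$-approximation for \dvd.
\end{theorem}

Finally, Karakostas~\cite{Karakostas} approximates \vc within
$2-\Theta(1/\sqrt{\log n})$. In Section~\ref{sec:vc} we show that the
lower order term has the right form.

\begin{theorem}\label{thm:vc}
Let $\eps\in(0,1/10)$ be a constant. Unless $\collapse$, \vc has no
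polynomial time $\bigl(2-(\log n)^{-1/10+\eps}\bigr)$-approximation on
$n$-vertex graphs.
\end{theorem}

The only hardness result used in the proofs is that of \lc.

\subsection{Overview of Techniques}
To prove Theorem~\ref{thm:main} we must create a gap $C$ with an
instance of size $N^{\mathrm{poly}(C)}$, where $N$ is the size of the
input formula. There are three steps.

\paragraph{A game whose answers are vectors.}
We take $m$ positions and put an independent \lc edge between every two
of them. This arrangement goes back to Chuzhoy and Naor~\cite{CN}, and
is used in essentially our form in~\cite{OAI-VC}. When the vertices held
by one position are resampled, an honest prover changes its answer at
that position only, while a cheating prover must change it at about half
of the positions or more. We encode answers as unit vectors and prove a
direct product theorem for this game. Honest answers to neighboring
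questions are then almost equal, and cheating answers are almost
orthogonal.

\paragraph{A short test.}
The valid answers to a question define a seminorm, and the gradient of a
$1$-Lipschitz function lies in their symmetric convex hull. The idea of
decoding the gradient of a distance function in this way appears
in~\cite{OAI-VC}. There, as in the long code, each label of a position
has its own coordinate. Since there are $2^{\mathrm{poly}(C)}$ labels,
the size is doubly exponential in $C$. We instead project the answer
vectors to dimension $\mathrm{poly}(C)$, in a way that approximately
preserves inner products on their \emph{entire convex hull}. The labels
are then no longer coordinates, and we do not try to list them. We use
the Gaussian Riesz transform, which turns Lipschitz functions into
vector fields with values in the convex hull, and covariances into inner
products. At each point of the space these fields form a mixed strategy
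for the game. The outcome is a test in the spirit of the one free bit
test of Bansal and Khot~\cite{BK}, with singly exponential size.

\paragraph{From tests to cycles.}
As in Svensson's gadget~\cite{Svensson}, each test demands that a set of
points precede a shifted copy of that set, and soundness is proved by
cutting a topological order at a median. Our shift permutes $r$
independent Gaussian blocks. A satisfying assignment ranks the blocks,
and the ranking advances by one step along nearly every edge. A
permutation of $\mathrm{polylog}(C)$ blocks can have order $C$, so this
step costs almost nothing in size.

\section{Preliminaries}
\label{sec:prelims}
Logarithms are to base $2$. For a vector, $|\cdot|$ is the Euclidean
norm. A loop in a digraph counts as a directed cycle.

\begin{definition}
\fas (respectively \fvs): Given a digraph $D=(V,A)$, find a smallest set
of edges (respectively vertices) which meets every directed cycle.
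\end{definition}

\begin{definition}
\ded: Given a DAG with non-negative edge weights and an integer $k$,
find a lightest set of edges which meets every directed path with $k$
edges. \dvd: Given a DAG and $k$, find a smallest set of vertices which
meets every directed path with $k$ vertices.
\end{definition}

A \lc instance consists of a bipartite graph $(U_1,U_2,E)$, an alphabet
$\Sigma$, and a map $f_e:\Sigma\to\Sigma$ for each edge $e$. Labels
$\alpha$ for $u_1$ and $\beta$ for $u_2$ \emph{satisfy} the edge
$e=(u_1,u_2)$ if $f_e(\alpha)=\beta$. The \emph{value} of the instance
is the largest fraction of edges satisfied by one labeling of the
vertices. The PCP theorem~\cite{ALMSS}, in the regular form of
Feige~\cite{Feige}, and parallel repetition~\cite{Raz} give the
following.

\begin{theorem}\label{thm:lc}
Given a 3CNF formula of size $N$ and $\zeta\in(0,1/2)$, one can
construct deterministically in time $N^{O(\log(1/\zeta))}$ a \lc
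instance on a biregular graph, with $\log|\Sigma|=O(\log(1/\zeta))$,
whose value is $1$ if the formula is satisfiable and at most $\zeta$
otherwise.
\end{theorem}

We also use the deterministic Johnson--Lindenstrauss lemma. The entries
of the matrix can be made rational by rounding.

\begin{theorem}[Engebretsen, Indyk and O'Donnell~\cite{EIO}]
\label{thm:jl}
Given a finite set $\mc{S}$ of at least two rational vectors and
$\delta\in(0,1/2)$, one can compute deterministically, in time
polynomial in the input length and $1/\delta$, a rational linear map
$\Phi$ into $\R^d$ with $d=O(\delta^{-2}\log|\mc{S}|)$ such that
$(1-\delta)|u|\le|\Phi u|\le(1+\delta)|u|$ for all $u\in\mc{S}$.
\end{theorem}

\subsection{Lipschitz Functions on Gaussian Space}
Means, variances and covariances of functions on $\R^p$ refer to a
standard Gaussian input $z$. The operator in the next lemma is the
Gaussian Riesz transform~\cite{Meyer}. The facts about Hermite
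expansions used in its proof can be found in~\cite{Bogachev}.

\begin{lemma}\label{lem:riesz}
To every Lipschitz function $F:\R^p\to\R$ one can assign a bounded
measurable vector field $\mc{R}F:\R^p\to\R^p$ with the following
properties.
\begin{enumerate}
\item $\E\ip{\mc{R}F(z)}{\mc{R}F'(z)}=\Cov(F,F')$ for all Lipschitz
$F,F'$.
\item If $K\subseteq\R^p$ is compact and convex, and
$F(x)-F(x')\le\max_{v\in K}\ip{v}{x-x'}$ for all $x,x'$, then
$\mc{R}F(z)\in K$ for all $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
The gradient $\nabla F$ exists almost everywhere and is bounded. With
$z'$ a standard Gaussian vector, set
\[
\mc{R}F(z)=\int_0^\infty\frac{e^{-\tau}}{\sqrt{\pi\tau}}\;
\E_{z'}\Bigl[\nabla F\bigl(e^{-\tau}z+\sqrt{1-e^{-2\tau}}\,z'\bigr)
\Bigr]\,d\tau .
\]
The weight $e^{-\tau}/\sqrt{\pi\tau}$ has integral $1$, so $\mc{R}F(z)$
is an average of gradients of $F$. Under the hypothesis of the second
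property, every gradient $g$ of $F$ satisfies
$\ip{g}{x}\le\max_{v\in K}\ip{v}{x}$ for all $x$. Hence $g\in K$, and
the second property follows.

For the first, let $F=\sum_{j\ge0}F_j$ be the expansion by Hermite
degree. As $F$ is Lipschitz, $\nabla F=\sum_{j\ge1}\nabla F_j$ in $L^2$.
The coordinates of $\nabla F_j$ have Hermite degree exactly $j-1$, and
$\E\ip{\nabla F_j}{\nabla F'_j}=j\,\E[F_jF'_j]$. The expectation over
$z'$ multiplies $\nabla F_j$ by $e^{-(j-1)\tau}$. Since
$\int_0^\infty e^{-j\tau}(\pi\tau)^{-1/2}d\tau=j^{-1/2}$, we get
$\mc{R}F=\sum_{j\ge1}j^{-1/2}\nabla F_j$. By orthogonality,
$\E\ip{\mc{R}F}{\mc{R}F'}=\sum_{j\ge1}\E[F_jF'_j]=\Cov(F,F')$. \qed
\end{proof}

\section{A Vector Game from \lc}
\label{sec:game}
Fix a \lc instance and integers $t\ge1$ and $m\ge2$. A \emph{position}
is a pair $(c,i)\in[t]\times[m]$, and a \emph{slot} is a pair
$(c,\{i,j\})$ with $c\in[t]$ and distinct $i,j\in[m]$. A \emph{question}
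$Q$ places an edge of $E$ in every slot. In the slot $(c,\{i,j\})$ with
$i<j$, position $(c,i)$ \emph{holds} the endpoint in $U_1$ and position
$(c,j)$ holds the endpoint in $U_2$. Let $\mc{Q}$ be the set of
questions.

An \emph{answer} $a$ has a label $a_{c,i,j}\in\Sigma$ for every $c$ and
every ordered pair $i\ne j$. This label is meant for the endpoint held
by $(c,i)$ in the slot $(c,\{i,j\})$. We write
$a_{c,i}=(a_{c,i,j})_{j\ne i}$. The answer is \emph{valid} for $Q$ if in
every slot its two labels satisfy the edge. The set $\mc{C}(Q)$ of valid
answers is non-empty. A \emph{strategy} chooses $a(Q)\in\mc{C}(Q)$ for
every $Q$.

Each answer is represented by the unit vector
\[
w(a)=m^{-t/2}\sum_{I=(i_1,\dots,i_t)\in[m]^t}
\mathbf{e}_{(I,\,a_{1,i_1},\dots,a_{t,i_t})},
\]
where the $\mathbf{e}$'s are the standard basis vectors indexed by
$[m]^t\times(\Sigma^{m-1})^t$. For a uniformly random $I\in[m]^t$,
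\begin{equation}\label{eqn:agree}
\ip{w(a)}{w(a')}=\Pr_I\bigl[a_{c,i_c}=a'_{c,i_c}
\text{ for all }c\in[t]\bigr].
\end{equation}

For $J=(j_1,\dots,j_t)\in[m]^t$, a \emph{$J$-resampling} of $Q$ is
obtained as follows. Independently for every $c$ and every $i\ne j_c$,
replace the edge in the slot $(c,\{i,j_c\})$ by a uniformly random edge
incident to the endpoint held by $(c,i)$. Thus only the positions
$(c,j_c)$ receive new vertices. A \emph{random pair} $(Q,Q')$ consists
of a uniform $Q\in\mc{Q}$ and a $J$-resampling $Q'$ of it, for an
independent uniform $J$.

\begin{theorem}\label{thm:game}
The game has the following properties.
\begin{itemize}
\item \textnormal{(Completeness)} If the \lc instance has value $1$,
there is a strategy $a$ with $|w(a(Q_1))-w(a(Q_2))|^2\le 2t/m$ whenever
$Q_1$ and $Q_2$ are $J$-resamplings of one question, for the same $J$.
\item \textnormal{(Soundness)} If it has value at most $\zeta$, then for
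any two strategies $a,a'$ and a random pair $(Q,Q')$,
\[
\E\ip{w(a(Q))}{w(a'(Q'))}\le(3/4)^t+tm^2\zeta^{1/3}.
\]
\end{itemize}
\end{theorem}
\begin{proof}
For completeness, answer according to a labeling which satisfies all the
edges. The two answers agree at all positions other than the $(c,j_c)$.
By~\eqref{eqn:agree} the inner product of their vectors is at least
$1-t/m$, which gives the bound.

For soundness let $\theta=\zeta^{1/3}$. For a question $Q$, an index $c$
and $i\ne j$, let $\mu^Q_{c,i,j}$ be the distribution of the label
$a'(Q')_{c,i,j}$, conditioned on $Q$ and on $j_c=j$. Under this
conditioning the slot $(c,\{i,j\})$ is resampled. Therefore
$\mu^Q_{c,i,j}$ depends on the edge of $Q$ in that slot \emph{only
through the endpoint held by $(c,i)$}. Let $p^Q_{c,i,j}$ be the
probability which $\mu^Q_{c,i,j}$ gives to $a(Q)_{c,i,j}$.

We claim that for every slot $(c,\{i,j\})$,
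\begin{equation}\label{eqn:twoway}
\E_Q\bigl[p^Q_{c,i,j}\;p^Q_{c,j,i}\bigr]\le\zeta .
\end{equation}
Indeed, suppose $i<j$ and fix the edges in all the other slots. Then
$\mu^Q_{c,i,j}$ attaches a distribution on labels to each vertex of
$U_1$, and $\mu^Q_{c,j,i}$ attaches one to each vertex of $U_2$. Label
all vertices independently from these distributions. Let $e\in E$, and
let $Q$ be the question with $e$ in the remaining slot. The labels
$a(Q)_{c,i,j}$ and $a(Q)_{c,j,i}$ satisfy $e$, so the random labeling
satisfies $e$ with probability at least $p^Q_{c,i,j}\,p^Q_{c,j,i}$.
Averaging over $e$, and then over the other slots,
proves~\eqref{eqn:twoway}.

Call $(c,i,j)$ \emph{heavy} for $Q$ if $p^Q_{c,i,j}\ge\theta$. Call $Q$
\emph{bad} if both $(c,i,j)$ and $(c,j,i)$ are heavy for some slot.
By~\eqref{eqn:twoway}, Markov's inequality and a union bound, $Q$ is bad
with probability at most $(tm^2/2)\zeta/\theta^2=tm^2\theta/2$.

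Now draw $I$ independently of $Q,J,Q'$. If
$a(Q)_{c,i_c}=a'(Q')_{c,i_c}$ for all $c$, then one of the following
events occurs.
\begin{enumerate}
\item $Q$ is bad.
\item For some $c$ we have $i_c\ne j_c$, the triple $(c,i_c,j_c)$ is not
heavy, and $a'(Q')_{c,i_c,j_c}=a(Q)_{c,i_c,j_c}$. For a given $c$,
conditioning on $Q,i_c,j_c$ shows that this has probability at most
$\theta$. The total is at most $t\theta$.
\item $Q$ is not bad, and for every $c$ either $i_c=j_c$ or
$(c,i_c,j_c)$ is heavy. Given such a $Q$, at most
$m+\binom m2\le\frac34m^2$ pairs $(i_c,j_c)$ qualify for each $c$. The
$t$ pairs are independent, so the probability is at most $(3/4)^t$.
\end{enumerate}
Since $tm^2\theta/2+t\theta\le tm^2\theta$, the bound follows
from~\eqref{eqn:agree}. \qed
\end{proof}

\section{A Short Test}
\label{sec:test}
From here on $r\ge1$ is an integer, and $\eta,\delta\in(0,1/10]$ are
reciprocals of integers. For a 3CNF formula of size $N$ we put
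\begin{equation}\label{eqn:Z}
b=\frac2\delta,\qquad \Lambda=\log\frac{r}{\delta\eta},\qquad
Z=r\,\Lambda^7\,\delta^{-4}\,\eta^{-6}\log N .
\end{equation}
Permutations of $[r]$ act on $r$-tuples by permuting their entries.

\begin{definition}
A \emph{test system} consists of
\begin{itemize}
\item finite sets $\mc{Q}$ and $\Omega$, and maps
$Q_1,\dots,Q_b:\Omega\to\mc{Q}$;
\item a finite set $X_0\subset\R^d$ with $X_0=-X_0$, and the set
$X=X_0^r$;
\item sets $B_Q(x)\subseteq X$, for $Q\in\mc{Q}$ and $x\in X$, with
$x\in B_Q(x)$ and $B_Q(\sigma x)=\sigma B_Q(x)$ for every permutation
$\sigma$ of $[r]$.
\end{itemize}
A \emph{point} is an element of $\mc{Q}\times X$, and a \emph{test} is
an element of $\Omega\times X$. The set of points of the test
$h=(\omega,x)$ is
\[
P(h)=\bigcup_{\ell\in[b]}\{Q_\ell(\omega)\}\times
B_{Q_\ell(\omega)}(x).
\]
\end{definition}

All our results are derived from the following theorem, whose proof
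occupies this section.

\begin{theorem}\label{thm:test}
Given a 3CNF formula of size $N$ and $r,\eta,\delta$, one can construct
deterministically in time $2^{O(Z)}$ a test system with the following
properties.
\begin{itemize}
\item \textnormal{(Completeness)} If the formula is satisfiable, there
are vectors $v_Q\in\R^d$, defining maps
$\lambda_Q(x_1,\dots,x_r)=(\ip{v_Q}{x_1},\dots,\ip{v_Q}{x_r})$, and a
coupling of a uniform test $h=(\omega,x)$ with a random vector
$\Gamma\in\R^r$, as follows. Given $\omega$, the coordinates of $\Gamma$
are independent centered Gaussians of standard deviation at least $0.9$.
With probability at least $1-2\eta$,
\begin{equation}\label{eqn:close}
\|\lambda_Q(x')-\Gamma\|_\infty\le5\eta
\quad\text{for all }(Q,x')\in P(h).
\end{equation}
\item \textnormal{(Soundness)} Suppose the formula is unsatisfiable. For
each $Q$ let $S_Q\subseteq X$ have size at most $|X|/2$, and for each
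$\omega$ let $L(\omega)\subseteq[b]$ have size $b/2$. Then at most a
$500\delta$ fraction of the tests $(\omega,x)$ satisfy
\begin{equation}\label{eqn:inside}
B_{Q_\ell(\omega)}(x)\subseteq S_{Q_\ell(\omega)}
\quad\text{for all }\ell\in L(\omega).
\end{equation}
\end{itemize}
\end{theorem}

Let $t$ be the least even integer with $(3/4)^t\le\delta\eta^2/2$, and
let
\[
m=8t\eta^{-2}\Bigl\lceil\log\frac{2br}{\eta}\Bigr\rceil,\qquad
\zeta=\Bigl(\frac{\delta\eta^2}{2tm^2}\Bigr)^3 .
\]
Apply Theorem~\ref{thm:lc} with this $\zeta$ and form the game of
Section~\ref{sec:game}. The soundness bound of Theorem~\ref{thm:game} is
then at most $\delta\eta^2$. We have $t=O(\Lambda)$,
$m=O(\Lambda^2\eta^{-2})$ and $\log|\Sigma|=O(\Lambda)$. Let $W$ be the
set of the vectors $w(a)$ of all answers, valid or not. These vectors
are rational, and $\log|W|\le tm^2\log|\Sigma|=O(\Lambda^6\eta^{-4})$.

\subsection{Compressing the Answers}
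Let $s=27/(\delta\eta)^2$, and let $\mc{S}$ be the set of sums of at
most $s$ vectors from $W\cup(-W)$, with repetitions allowed.
Theorem~\ref{thm:jl}, applied to $\mc{S}$ and $\delta$, gives a map
$\Phi$ into $\R^d$ with
\[
d=O(\delta^{-2}s\log|W|)=O(\Lambda^6\delta^{-4}\eta^{-6}).
\]
We work with $r$ blocks. Let $\Psi$ be the map which applies $\Phi$ to
each entry of an $r$-tuple of vectors. For $\rho\in[r]$, let $w_\rho(a)$
be the $r$-tuple with $w(a)$ in entry $\rho$ and zeros elsewhere. Define
\begin{align*}
K&=\conv\{\pm w_\rho(a)\mid \rho\in[r],\ a\text{ an answer}\},\\
K_Q&=\conv\{\pm w_\rho(a)\mid \rho\in[r],\ a\in\mc{C}(Q)\}\subseteq K.
\end{align*}
Maurey's sampling argument~\cite{Pisier} extends the guarantee on $\Phi$
to all of $K$.

\begin{lemma}\label{lem:hull}
For all $u,u'\in K$,
\[
\bigl|\ip{\Psi u}{\Psi u'}-\ip{u}{u'}\bigr|\le
6\delta\bigl(|\Psi u|^2+|\Psi u'|^2\bigr)+24\delta\eta^2 .
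\]
\end{lemma}
\begin{proof}
Let $y\in K$. Write $y$ as the mean of a random vector of the form
$\pm w_\rho(a)$, and let $\tilde y$ be the average of $s$ independent
copies of that vector. Since $|w_\rho(a)|=1$ and
$|\Psi w_\rho(a)|^2\le2$,
\[
\E\bigl[|y-\tilde y|^2+|\Psi(y-\tilde y)|^2\bigr]\le 3/s
=(\delta\eta/3)^2 .
\]
Fix an outcome in which both $|y-\tilde y|$ and $|\Psi(y-\tilde y)|$ are
at most $\delta\eta/3$. Every block of $s\tilde y$ lies in $\mc{S}$, so
$\bigl||\Psi\tilde y|-|\tilde y|\bigr|\le\delta|\tilde y|$. Writing
$\alpha=|\Psi y|$ and $\beta=|y|$, the triangle inequality gives
$|\alpha-\beta|\le\delta\beta+\delta\eta$. Hence
$\beta\le2(\alpha+\delta\eta)$. It follows that
$|\alpha-\beta|\le2\delta(\alpha+\eta)$ and
$\alpha+\beta\le3(\alpha+\eta)$, and so
\begin{equation}\label{eqn:norms}
\bigl||\Psi y|^2-|y|^2\bigr|\le6\delta(\alpha+\eta)^2
\le12\delta\bigl(|\Psi y|^2+\eta^2\bigr).
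\end{equation}
The vectors $y_\pm=(u\pm u')/2$ lie in $K$. They satisfy
$\ip{u}{u'}=|y_+|^2-|y_-|^2$, and the same identity holds after applying
$\Psi$. Also $|\Psi y_+|^2+|\Psi y_-|^2=(|\Psi u|^2+|\Psi u'|^2)/2$.
Adding~\eqref{eqn:norms} for $y_+$ and $y_-$ proves the lemma. \qed
\end{proof}

\subsection{Lipschitz Functions Are Nearly Uncorrelated}
Each question $Q$ defines a seminorm on $(\R^d)^r$,
\[
\|x\|_Q=\max_{u\in K_Q}\ip{\Psi u}{x}
=\max_{\rho\in[r]}\ \max_{a\in\mc{C}(Q)}|\ip{\Phi w(a)}{x_\rho}| .
\]
It is invariant under permutations of the blocks, and $\|x\|_Q\le2|x|$.
The next lemma is the core of the soundness analysis.

\begin{lemma}\label{lem:cov}
Suppose the formula is unsatisfiable. For each $Q$ let
$F_Q:(\R^d)^r\to[0,\eta]$ be $1$-Lipschitz with respect to
$\|\cdot\|_Q$. Then, for a random pair $(Q,Q')$,
\[
\E_{Q,Q'}\bigl|\Cov(F_Q,F_{Q'})\bigr|\le28\,\delta\eta^2 .
\]
\end{lemma}
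\begin{proof}
Fix $z\in(\R^d)^r$. By the second property in Lemma~\ref{lem:riesz}, for
every $Q$ there is $u_Q\in K_Q$ with $\mc{R}F_Q(z)=\Psi u_Q$. Write
$u_Q$ as the mean of a random vector $\pm w_{\rho(Q)}(a(Q))$ with
$a(Q)\in\mc{C}(Q)$. Sampling these vectors for all $Q$ gives a random
strategy $a$. An independent repetition gives a second strategy $a'$.
For all $\rho,\rho'$ we have
$0\le\ip{w_\rho(a(Q))}{w_{\rho'}(a'(Q'))}\le\ip{w(a(Q))}{w(a'(Q'))}$.
Theorem~\ref{thm:game} therefore yields
\[
\E_{Q,Q'}|\ip{u_Q}{u_{Q'}}|\le
\E_{a,a'}\,\E_{Q,Q'}\ip{w(a(Q))}{w(a'(Q'))}\le\delta\eta^2 .
\]
By Lemma~\ref{lem:hull},
\[
\E_{Q,Q'}\bigl|\ip{\mc{R}F_Q(z)}{\mc{R}F_{Q'}(z)}\bigr|
\le25\delta\eta^2+6\delta\,\E_{Q,Q'}
\bigl[|\mc{R}F_Q(z)|^2+|\mc{R}F_{Q'}(z)|^2\bigr].
\]
This holds for every $z$, and we now average over a Gaussian $z$. By the
first property in Lemma~\ref{lem:riesz}, the average of the left side is
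at least $\E_{Q,Q'}|\Cov(F_Q,F_{Q'})|$. By the same property,
$\E_z|\mc{R}F_Q(z)|^2=\Var(F_Q)\le\eta^2/4$ for every $Q$. So the
average of the right side is at most $28\delta\eta^2$. \qed
\end{proof}

\subsection{Constructing the Test System}

\subsubsection{Discretization.}
For an even integer $H$, divide $\R$ into $H$ intervals of equal
Gaussian measure. Choose a rational representative in each,
symmetrically about $0$, taking the representative of each unbounded
interval within distance $1$ of its finite endpoint. Every interval has
length at least $2/H$, so this takes time polynomial in $H$. Let $Y$ be
the set of representatives, and let $X_0=Y^d$ and $X=X_0^r$.

For $z\in(\R^d)^r$, let $\bar z\in X$ be obtained by replacing each
coordinate with the representative of its interval. If $z$ is a standard
Gaussian vector, then $\bar z$ is uniform on $X$. The bounded intervals
have total length $O(\sqrt{\log H})$ and each has measure $1/H$. The two
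unbounded intervals contribute $O(1/H)$ to the expected error in a
coordinate. Hence $\E|z-\bar z|=O(rd\sqrt{\log H}/H)$.

Call $z$ \emph{typical} if $|z-\bar z|\le\eta/2$. A typical $z$ has
$\|z-\bar z\|_Q\le\eta$ for every $Q$. By Markov's inequality we can
choose $H$ with $\log H=O(\Lambda)$ so that
\begin{equation}\label{eqn:typical}
\Pr[z\text{ is not typical}]\le\delta\eta .
\end{equation}
Define $B_Q(x)=\{x'\in X\mid\|x-x'\|_Q\le3\eta\}$. These sets have the
required symmetry under permutations of the blocks.

\subsubsection{Questions.}
Choose $Q_0\in\mc{Q}$ and $J\in[m]^t$ uniformly, and let
$Q_1,\dots,Q_b$ be independent $J$-resamplings of $Q_0$. If
$\Delta_1,\Delta_2$ are the two degrees of the \lc graph, then each of
the $bt(m-1)$ resampled edges can be selected by a uniform element of
$[\Delta_1\Delta_2]$. The whole experiment is thus a function of a
uniform element $\omega$ of
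\[
\Omega=\mc{Q}\times[m]^t\times[\Delta_1\Delta_2]^{bt(m-1)} .
\]
Condition on $J$, on the edges which are not resampled, and on the
retained endpoints of the other edges. Then $Q_0,Q_1,\dots,Q_b$ are
independent and identically distributed. Consequently, for
$\ell\ne\ell'$, the pair $(Q_\ell,Q_{\ell'})$ is distributed as
$(Q_0,Q_1)$, that is, as a random pair.

\subsubsection{Size.}
Since $\log|E|=O(\Lambda\log N)$, we have
\begin{align*}
\log|\Omega|&=O\bigl((tm^2+btm)\Lambda\log N\bigr)
=O(\Lambda^6\delta^{-1}\eta^{-4}\log N),\\
\log|X|&=rd\log H=O(r\Lambda^7\delta^{-4}\eta^{-6}).
\end{align*}
Both are $O(Z)$. The size of $\mc{S}$ and the dimension of its vectors
are $2^{O(Z)}$. Each seminorm is evaluated exactly by enumerating the
answers. So the construction takes time $2^{O(Z)}$.

\begin{proof}[of Theorem~\ref{thm:test}]
Generate a uniform test as $h=(\omega,\bar z)$, with $\omega$ uniform
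and $z$ an independent standard Gaussian vector. We write $Q_\ell$ for
$Q_\ell(\omega)$.

\emph{Completeness.} Take the strategy $a$ from Theorem~\ref{thm:game}.
Let $v_Q=\Phi w(a(Q))$ and $\Gamma=\lambda_{Q_1}(z)$. As
$|v_{Q_1}|\ge1-\delta\ge0.9$, the vector $\Gamma$ has the stated
distribution. Differences of two vectors of $W$ lie in $\mc{S}$, so
$|v_{Q_\ell}-v_{Q_1}|^2\le4t/m$ for all $\ell$. By the Gaussian tail
bound and the choice of $m$,
\[
\Pr\bigl[\|\lambda_{Q_\ell}(z)-\Gamma\|_\infty>\eta
\text{ for some }\ell\bigr]\le2br\,e^{-\eta^2m/(8t)}\le\eta .
\]
With probability at least $1-2\eta$, this event does not occur and $z$
is typical. In that case, let $x'\in B_{Q_\ell}(\bar z)$. Since
$a(Q_\ell)$ is valid for $Q_\ell$,
\[
\|\lambda_{Q_\ell}(x')-\lambda_{Q_\ell}(z)\|_\infty
\le\|x'-z\|_{Q_\ell}\le3\eta+\eta ,
\]
and~\eqref{eqn:close} follows.

\emph{Soundness.} Let $S^\circ_Q=\{x\in X\mid B_Q(x)\subseteq S_Q\}$.
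With $\dist_Q$ denoting distance in the seminorm $\|\cdot\|_Q$, put
\[
F_Q(z)=\min\bigl\{\eta,\ \max\{0,\ 2\eta-\dist_Q(z,S^\circ_Q)\}\bigr\},
\]
and put $F_Q=0$ if $S^\circ_Q$ is empty. These functions satisfy the
hypothesis of Lemma~\ref{lem:cov}. Suppose $z$ is typical. If
$\bar z\in S^\circ_Q$, then $F_Q(z)=\eta$. If $F_Q(z)>0$, then
$\dist_Q(\bar z,S^\circ_Q)<3\eta$, and so $\bar z\in S_Q$. The second
fact and~\eqref{eqn:typical} give
$\E F_Q\le(1/2+\delta\eta)\eta\le0.51\eta$.

For each $\omega$ define
\[
G_\omega(z)=\frac{2}{b\eta}\sum_{\ell\in L(\omega)}F_{Q_\ell}(z).
\]
Then $\E_zG_\omega\le0.51$, and
\[
\Var(G_\omega)\le\frac1{2b}+\frac4{b^2\eta^2}
\sum_{\substack{\ell,\ell'\in[b]\\ \ell\ne\ell'}}
\bigl|\Cov(F_{Q_\ell},F_{Q_{\ell'}})\bigr| .
\]
The right side does not involve $L(\omega)$, and each
$(Q_\ell,Q_{\ell'})$ is a random pair. By Lemma~\ref{lem:cov},
$\E_\omega\Var(G_\omega)\le\delta/4+112\delta\le113\delta$. If $z$ is
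typical and $(\omega,\bar z)$ satisfies~\eqref{eqn:inside}, then
$G_\omega(z)=1$. Applying Chebyshev's inequality for each $\omega$, the
probability of~\eqref{eqn:inside} is at most
$\delta\eta+113\delta/0.49^2\le500\delta$. \qed
\end{proof}

\section{Hardness of Approximation for \fas}
\label{sec:fas}
We deduce Theorem~\ref{thm:main} from the structural theorem below. The
quantity $Z$ is as in~\eqref{eqn:Z}.

\begin{theorem}\label{thm:structure}
Given a 3CNF formula of size $N$, parameters $\eta,\delta$, and a
permutation $\sigma$ of $[r]$ of order $M\ge2$, one can construct
deterministically in time $2^{O(Z)}$ a digraph $D=(V,A)$, possibly with
loops, with the following properties.
\begin{itemize}
\item \textnormal{(Completeness)} If the formula is satisfiable, then
$V$ has a partition into $V_*,V_0,\dots,V_{M-1}$ with
$|V_*|\le5r^2\eta|V|$ and $|V_0|=\dots=|V_{M-1}|$, such that every edge
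with both ends outside $V_*$ goes from some $V_i$ to $V_{i+1\bmod M}$.
\item \textnormal{(Soundness)} If the formula is unsatisfiable, then
every acyclic induced subgraph of $D$ has at most $1000\delta|V|$
vertices.
\end{itemize}
\end{theorem}
\begin{proof}
Take the test system of Theorem~\ref{thm:test}. Let $\sigma$ act on
points and tests through their second component, so that
$P(\sigma h)=\sigma P(h)$. The vertices of $D$ are the tests, and
\[
(h,h')\in A\iff\sigma P(h)\cap P(h')\ne\emptyset .
\]

\emph{Completeness.} The \emph{ranking} of a vector in $\R^r$ with
distinct coordinates is the linear order which it induces on $[r]$. Call
a test $h$ \emph{regular} if all the vectors $\lambda_Q(x)$ with
$(Q,x)\in P(h)$ have distinct coordinates and share one ranking $o(h)$.
Let $V_*$ be the set of the other tests.

If~\eqref{eqn:close} holds and every two coordinates of $\Gamma$ differ
by more than $10\eta$, then $h$ is regular. Given $\omega$, the
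difference of two coordinates is a Gaussian of variance more than $1$,
so it lies in $[-10\eta,10\eta]$ with probability at most $8\eta$. As
$r\ge2$, we get $|V_*|/|V|\le2\eta+8\eta\binom r2\le5r^2\eta$.

A permutation other than the identity changes every ranking. Hence all
orbits of $\sigma$ on rankings have size $M$, and there is a map $\psi$
from rankings to $\mathbb{Z}_M$ with $\psi(\sigma o)=\psi(o)+1$. Let
$V_i$ consist of the regular tests with $\psi(o(h))=i$. Since
$\lambda_Q(\sigma x)=\sigma\lambda_Q(x)$, for regular $h$ every point of
$\sigma P(h)$ has the ranking $\sigma o(h)$. So $h\mapsto\sigma h$ is an
injection from $V_i$ to $V_{i+1\bmod M}$, and these sets all have the
same size. If $(h,h')$ is an edge between regular tests, then a common
point of $\sigma P(h)$ and $P(h')$ shows that $o(h')=\sigma o(h)$, as
required.

\emph{Soundness.} Let $V'\subseteq V$ induce an acyclic subgraph, and
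let $\pos:V'\to\{1,\dots,|V'|\}$ be a topological order. Give each point
$p$ the level
\[
\lev(p)=\max\{\pos(h)\mid h\in V',\ p\in\sigma P(h)\},
\]
where the maximum of the empty set is $0$. For every $h\in V'$,
\begin{equation}\label{eqn:levels}
\lev(p)<\pos(h)\le\lev(p')\quad\text{for all }p\in P(h),\
p'\in P(\sigma h).
\end{equation}
The second inequality holds by definition. The first holds because every
$h'\in V'$ with $p\in\sigma P(h')$ has an edge to $h$.

For each $Q$, let $\nu_Q$ be a median of $\lev(Q,x)$ over $x\in X$. Both
\[
S^-_Q=\{x\mid\lev(Q,x)<\nu_Q\}\quad\text{and}\quad
S^+_Q=\{x\mid\lev(Q,x)>\nu_Q\}
\]
have size at most $|X|/2$. Different questions may have different
medians, so for each $\omega$ we sort the $b$ numbers
$\nu_{Q_\ell(\omega)}$. This splits $[b]$ into halves
$L^{\rm low}(\omega)$ and $L^{\rm high}(\omega)$, and gives a number
$\theta(\omega)$ which is at least every median in the lower half and at
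most every median in the upper half.

Let $h=(\omega,x)\in V'$. By~\eqref{eqn:levels} there are two cases.
\begin{itemize}
\item If $\pos(h)\le\theta(\omega)$, then
$B_{Q_\ell(\omega)}(x)\subseteq S^-_{Q_\ell(\omega)}$ for all
$\ell\in L^{\rm high}(\omega)$.
\item If $\pos(h)>\theta(\omega)$, then
$B_{Q_\ell(\omega)}(\sigma x)\subseteq S^+_{Q_\ell(\omega)}$ for all
$\ell\in L^{\rm low}(\omega)$.
\end{itemize}
By Theorem~\ref{thm:test}, and because $\sigma$ permutes the tests, each
case holds for at most $500\delta|V|$ tests. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
We may assume that $\eps<1/6$ and that $N$ is large. Set
$C=\lceil(\log N)^{1/\eps}\rceil$, $\eta=1/C$ and $\delta=10^{-4}$. Let
$\sigma$ be a product of disjoint cycles whose lengths are the first
$\lceil\log C\rceil$ primes. It acts on $r=O(\log^3C)$ elements, and its
order $M$ is at least $C$. Then
\[
Z=O(C^6\log^{10}C\cdot\log N)=o(C^{6+2\eps}),
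\]
so the digraph $D$ of Theorem~\ref{thm:structure} is built in
quasi-polynomial time.

If the formula is satisfiable, then $V_*\cup V_0$ is a feedback vertex
set of size at most $(5r^2+1)|V|/C$. Otherwise every feedback vertex set
has size at least $0.9|V|$. The ratio of these bounds exceeds
$C^{1-\eps}$.

Now apply the usual vertex splitting. The digraph $D'$ has an edge
$(v_{in},v_{out})$ for each $v\in V$ and an edge $(u_{out},v_{in})$ for
each $(u,v)\in A$. It has $n=2|V|$ vertices, and no loops or parallel
edges. A feedback vertex set $S$ of $D$ gives the feedback arc set
$\{(v_{in},v_{out})\mid v\in S\}$ and the feedback vertex set
$\{v_{in}\mid v\in S\}$ of $D'$. Conversely, take a feedback set of
either kind in $D'$, replace each edge by its head, and replace $v_{in}$
and $v_{out}$ by $v$. The result is a feedback vertex set of $D$ which
is no larger. So the three optima are equal.

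Since $\log n\le C^{6+2\eps}$, we have
$(\log n)^{1/6-\eps}\le C^{1-5\eps}<C^{1-\eps}$. An algorithm with this
approximation factor for either problem would therefore decide
satisfiability in quasi-polynomial time. \qed
\end{proof}

\section{The \ded Problem}
\label{sec:ded}
We first unroll the digraph of Theorem~\ref{thm:structure} into a DAG.
Let $T=k|V|/\delta$. The DAG $D^T$ has vertex set $V\times[T]$, and an
edge from $(u,i)$ to $(v,j)$ whenever $(u,v)\in A$ and $i<j$.

\begin{lemma}\label{lem:layers}
If the formula is satisfiable, then one can delete at most a
$1/M+5r^2\eta$ fraction of the vertices of $D^T$ and leave no path with
$M$ vertices. If it is unsatisfiable, then every vertex set which meets
all paths with $k$ vertices contains at least a $1-1001\delta$ fraction
of the vertices.
\end{lemma}
\begin{proof}
In the first case delete $(V_*\cup V_0)\times[T]$. The index of the part
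increases along every remaining edge, so a remaining path has at most
$M-1$ vertices.

In the second case, suppose that no path with $k$ vertices survives the
deletion. For $0\le j\le T$, let $g_j(v)$ be the largest number of
vertices on a surviving path that ends at $(v,i)$ for some $i\le j$, or
$0$ if there is no such path. This is non-decreasing in $j$ and less
than $k$. Hence the functions $g_j$ and $g_{j-1}$ are equal for all but
at most $k|V|=\delta T$ values of $j\in[T]$.

Take such a $j$. Let $(u,v)\in A$, and suppose that $(u,j)$ and $(v,j)$
survive. Some surviving path with $g_{j-1}(u)=g_j(u)\ge1$ vertices ends
at $(u,i)$ with $i<j$. It extends to $(v,j)$, so $g_j(v)>g_j(u)$. Thus
the survivors of layer $j$ induce an acyclic subgraph of $D$, and there
are at most $1000\delta|V|$ of them. In total at most a $1001\delta$
fraction of the vertices survives. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:ded}]
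Given a formula of large size $N$, put $n=2^{\lceil\log N\rceil^{32}}$
and $k=k(n)$, so that $k\le\lceil\log N\rceil$. Let $M=k$ for \dvd and
$M=\lfloor k/2\rfloor$ for \ded. Take $r=M$, let $\sigma$ be a cycle of
length $M$, and set $1/\delta=\lceil3000k/\eps\rceil$ and
$1/\eta=\lceil20k^4/\eps\rceil$. The ratio of the two bounds in
Lemma~\ref{lem:layers} is
\[
\frac{1-1001\delta}{1/M+5M^2\eta}\ge M-1001\delta M-5M^4\eta>M-\eps .
\]
This is the required gap for \dvd.

For \ded we use the gadget of Kenkre et al.~\cite{KPPS}. Split each
vertex of $D^T$ into an edge of weight $1$, and give the original edges
weight $|V|T+1$. Deleting all the unit edges is feasible, so an optimal
solution deletes only unit edges. Every path alternates between unit and
heavy edges. In the satisfiable case, delete the unit edges of the
vertex set from Lemma~\ref{lem:layers}. A surviving path then has at
most $M-1$ unit edges, and hence at most $2M-1<k$ edges. In the other
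direction, a surviving path with $k$ vertices in $D^T$ gives one with
$2k-1\ge k$ edges after splitting. So both bounds of
Lemma~\ref{lem:layers}, and with them the gap, carry over.

Finally, $Z=O(k^{30}\log N)=O(\log^{31}N)$. Both DAGs therefore have at
most $n$ vertices, and we pad them to exactly $n$ with isolated
vertices. The reduction runs in quasi-polynomial time. \qed
\end{proof}

\section{The \vc Problem}
\label{sec:vc}
Here negation takes the place of the permutation $\sigma$, as
in~\cite{OAI-VC}.

\begin{proof}[of Theorem~\ref{thm:vc}]
Let $C=\lceil(\log N)^{1/\eps}\rceil$, and apply Theorem~\ref{thm:test}
with $r=1$ and $\eta=\delta=1/C$. For large $N$, the number $n_0$ of
tests satisfies $\log n_0\le C^{10+2\eps}$. Write $-(Q,x)=(Q,-x)$. The
vertices of our graph are the tests $h$ with
$P(h)\cap(-P(h))=\emptyset$, and $h,h'$ are adjacent if
$P(h)\cap(-P(h'))\ne\emptyset$. Let $n\le n_0$ be the number of
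vertices.

Suppose the formula is satisfiable. The tests $h$ with $\lambda_Q(x)>0$
for all $(Q,x)\in P(h)$ are vertices, and they form an independent set.
A test is of this kind if~\eqref{eqn:close} holds and $\Gamma>5\eta$.
Since $\Pr[\Gamma>5\eta]\ge1/2-3\eta$, this set has size at least
$(1/2-5\eta)n_0$.

Suppose the formula is unsatisfiable. Given an independent set, let $S$
be the union of the sets $P(h)$ over its members. Then
$S\cap(-S)=\emptyset$, so $S_Q=\{x\mid(Q,x)\in S\}$ has size at most
$|X|/2$ for every $Q$. Every member satisfies~\eqref{eqn:inside}, for
any choice of the sets $L(\omega)$. Hence the independent set has size
at most $500\eta n_0$.

In the satisfiable case, the complement of an $\alpha$-approximate
vertex cover, for $1\le\alpha\le2$, is an independent set of size at
least
\[
\alpha(1/2-5\eta)n_0-(\alpha-1)n\ge(1-\alpha/2-10\eta)n_0 .
\]
This exceeds $500\eta n_0$ whenever $2-\alpha>1020\eta$. For large $N$
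we have $(\log n)^{-1/10+\eps}\ge C^{-1+9\eps}>1020\eta$. An algorithm
as in the theorem would therefore decide satisfiability in
quasi-polynomial time. \qed
\end{proof}

\end{document}
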